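\documentclass[12pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Log}{Log}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
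\newcommand{\fL}{\mathfrak{L}}
\newcommand{\MC}{\mathcal{M}_C}
\newcommand{\1}{\mathbf{1}}

\begin{document}
\title{Integral forms of lattice vertex algebras and the Hikita--Nakajima conjecture for quiver gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the torus fixed subscheme of the Coulomb branch of a quiver gauge theory.
Let $Q$ be any finite quiver, with loops and multiple edges allowed, and let the dimension and framing vectors be arbitrary.
We prove that the coordinate ring of the fixed subscheme is isomorphic to the cohomology ring of the corresponding Nakajima quiver variety, as predicted by Hikita's conjecture.
We also prove Nakajima's equivariant and quantized form of the conjecture.
Both isomorphisms hold over $\BZ$, and hence in every characteristic.
The main step is an identity for monopole operators in the integral form of a lattice vertex algebra.
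As an application, X.~Zhu's description of level-one Demazure modules holds in all simply-laced types.
\end{abstract}

\section{Introduction}

Nakajima quiver varieties and the Coulomb branches of quiver gauge theories form a principal family of examples in symplectic duality (see, for example, \cite{BFN1,BFN2,N1}).
The two spaces are built from the same data by very different constructions, and a basic problem is to recover invariants of one from the other.

Let $Q$ be a quiver with vertex set $Q_0$, and let $v,w\in\BN^{Q_0}$.
These data define a smooth quiver variety $\fM$ and an affine Coulomb branch $\MC$, on which the torus $T=\mathbb{G}_m^{Q_0}$ acts.
For this pair, Hikita's conjecture \cite{Hi} states that $H^*(\fM)$ is the coordinate ring of the fixed subscheme $\MC^T$.
The Coulomb branch has a $\BZ$-graded quantization $\A$, depending on the equivariant parameters of a torus $\BT$ that acts on $\fM$.
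Set
\begin{equation}\label{eq:B}
B(\A)=\A_0\Big/\sum_{n>0}\A_n\A_{-n}.
\end{equation}
Nakajima's extension of the conjecture states that $B(\A)\cong H^*_\BT(\fM)$ (see \cite[Section 8]{K1} and \cite{KS}).

Hikita verified his conjecture for Hilbert schemes of the plane, hypertoric varieties and Spaltenstein varieties of type A.
Kamnitzer, Tingley, Webster, Weekes and Yacobi \cite{K1} treated slices in affine Grassmannians of type ADE by means of a theorem of X.~Zhu \cite{Z}.
That theorem covers types A and D and some coweights in type E, and Besson and Hong \cite{BH} completed type $E_6$.
For Dynkin quivers, a weak form of Nakajima's extension was proved in \cite{K2}, and Dumanski and Krylov \cite{DK} obtained equivariant and $K$-theoretic results under conditions on the dimension vectors.
Krylov and Shlykov \cite{KS} settled the Jordan quiver.
For some dual pairs of a different origin, the conjecture is false \cite{HKM}.
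To our knowledge, it has remained open for general quivers.

We prove that, for all $Q$, $v$ and $w$,
\begin{equation}\label{eq:main}
\BZ[\MC^T]\cong H^*(\fM,\BZ)\quad\text{and}\quad B(\A)\cong H^*_\BT(\fM,\BZ)
\end{equation}
as graded rings (see Theorem \ref{th:main}).
We assume neither that $\MC$ is conical nor that $\BT$ has isolated fixed points on $\fM$.
As a consequence, Zhu's theorem holds for all coweights in types $E_7$ and $E_8$ (see Corollary \ref{cor:Zhu}).

Our setting follows the work of Mu and Zhao \cite{MZ} on lattice vertex algebras in prime characteristic.
They compute in the integral form of \cite{B,DG} and read the operators $Y(\iota(e_\alpha),x)$ as level-one currents, even when the form on the lattice degenerates.
The relation $\iota(e_\alpha)_{-1}\iota(e_\alpha)=0$ then bounds a Zhu algebra from above, and explicit modules show that the bound is attained.
We bound $B(\A)$ by a computation in this integral form, using the root lattice of $Q$, which may be indefinite or degenerate.
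At a vertex without loops, the relation above says that $1+tY(\iota(e_\alpha),x)$ is the exponential of a current.
The coefficients of a product of such operators turn out to be the monopole operators that generate $\BZ[\MC]$.
We split this product into a creation factor and an annihilation factor.
The first is defined over $\BZ$ (see Lemma \ref{lem:exp}), and the second preserves the homology of quiver varieties (see Lemmas \ref{lem:Hecke} and \ref{lem:soliton}).
It follows that every relation among tautological classes on $\fM$ holds on $\MC^T$ (see Proposition \ref{prop:upper}).
For the opposite bound, we show that the relations among monopole operators are quadratic (see Proposition \ref{prop:quad}).
This reduces the construction of a map $B(\A)\to H^*_\BT(\fM,\BZ)$ to one localization computation (see Proposition \ref{prop:lower}).

Several ingredients have earlier sources.
We rely on the Kirwan surjectivity theorem of McGerty and Nevins \cite{MN}.
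Generation of Coulomb branches by minuscule monopole operators is due to Weekes \cite{W}.
The realization of currents by lattice vertex operators goes back to \cite{FK}, and the products just described are the soliton operators of \cite{DJKM}.
Related generating series describe zastava spaces in \cite{MYZ}.
The lattice vertex algebra structure on the homology of moduli stacks of quiver representations is due to Joyce (see \cite{J}, and also \cite{DM}).
Further attributions are given where the ideas are used.

Section \ref{sec:2} collects the definitions and the known results that we need.
In Section \ref{sec:3}, we present $B(\A)$ by generators and relations and map it onto $H^*_\BT(\fM,\BZ)$.
In Section \ref{sec:4}, we use vertex operators to show that this map is injective.

Throughout, $\BN=\{0,1,2,\ldots\}$, dimension vectors are compared coordinatewise, and cohomology has integer coefficients unless another ring is shown.
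The symbol $\Res_z$ denotes the coefficient of $z^{-1}$.

\section{Quiver varieties, Coulomb branches and lattice vertex algebras}\label{sec:2}

In this section, we fix conventions for the three objects in the title and state the results that will be quoted.

Let $Q_1$ be the set of arrows of $Q$. Put $V_i=\BC^{v_i}$, $W_i=\BC^{w_i}$, and
\[
G=\prod_{i\in Q_0}GL(V_i),\qquad
N=\bigoplus_{(i\to j)\in Q_1}\Hom(V_i,V_j)\oplus\bigoplus_{i\in Q_0}\Hom(W_i,V_i).
\]
A point of $T^*N=N\oplus N^*$ is a representation of the doubled quiver together with maps $W_i\to V_i\to W_i$.
It is \emph{stable} if no nonzero subrepresentation is killed by the maps $V_i\to W_i$.
The quotient $\mathcal{Y}$ of the stable locus by $G$ is smooth and projective over $T^*N/\!/G$, and it carries tautological bundles $\V_i$.
The moment map is a transverse section of $\bigoplus_i\End\V_i$.
Its zero locus is the quiver variety $\fM=\fM(v)$ (see \cite{N1}).
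We keep $w$ fixed and omit it from the notation.

Let $T_F$ be the product of $(\BC^\times)^{Q_1}$, which rescales the arrows, and the diagonal torus of $\prod_iGL(W_i)$.
It acts on $N$ and dually on $N^*$.
Let $\BT=T_F\times\BC^\times$, where the last factor has weight $-1$ on $N$ and weight $0$ on $N^*$, and has equivariant parameter $\hbar$.
Note that scalar multiplication on $T^*N$ is given by a cocharacter of $\BT$.
Set $\Bbbk=H^*_\BT(\mathrm{pt})$.
A bar will denote the specialization $-\otimes_\Bbbk\BZ$ at which all parameters vanish.

Let $\Omega$ be a set with $v_i$ elements of each color $i\in Q_0$, indexing the standard basis of $\bigoplus_iV_i$.
We write $i(a)$ for the color of $a$, and $\dim S\in\BN^{Q_0}$ for the vector counting the colors in a colored set $S$.
Let $\fS$ be the Weyl group of $G$, and put
\[
P=\Bbbk[x_a\mid a\in\Omega],\qquad \Lambda=P^{\fS}=H^*_{G\times\BT}(\mathrm{pt}).
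\]
The Kirwan map $\kappa:\Lambda\to H^*_\BT(\fM)$ sends the $x_a$ to the Chern roots of the $\V_i$.

\begin{theorem}[{\cite[Section 7.3]{N2}, \cite{MN}}]\label{th:Kirwan}
The group $H^*(\fM)$ is free of finite rank and vanishes in odd degrees.
As a ring, it is generated by the Chern classes of the $\V_i$.
Consequently, $H^*_\BT(\fM)$ is a free $\Bbbk$-module with specialization $H^*(\fM)$, and $\kappa$ is surjective.
\end{theorem}

Loops are excluded in \cite{N2}, but the proof of the first assertion does not use this.
It consists of a decomposition of the diagonal on each fixed component of a contracting $\BC^\times$-action, followed by the Bia\l ynicki-Birula decomposition.

Let $\A$ be the quantized Coulomb branch algebra of $(G,N)$ with flavor torus $T_F$, defined in \cite{BFN1} as the equivariant Borel--Moore homology of the space of triples.
We take integer coefficients.
We also let loop rotation act trivially on $N$, which differs from \cite{BFN1} by a shift of the flavor parameters.
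For a coweight $\lambda\in\BZ^\Omega$, let $u^\lambda$ be the difference operator with $u^\lambda x_a=(x_a+\lambda_a\hbar)u^\lambda$, and set
\begin{equation}\label{eq:e}
\mathsf{e}_\lambda=
\prod_{\xi}\ \prod_{\langle\xi,\lambda\rangle\le j<0}(\xi+j\hbar)\Big/
\prod_{\beta}\ \prod_{0\le j<\langle\beta,\lambda\rangle}(\beta+j\hbar).
\end{equation}
Here $\xi$ runs over the weights of $G\times T_F$ on $N$, and $\beta$ runs over the roots of $G$.
Coweights of $G$ are ordered by dominance.

\begin{theorem}[{\cite[Sections 5 and 6]{BFN1}, \cite[Appendix A]{BFN2}}]\label{th:BFN}
The algebra $\A$ embeds in the algebra of $\fS$-invariant finite sums $\sum_\lambda f_\lambda u^\lambda$ with $f_\lambda\in\operatorname{Frac}P$.
For dominant $\lambda$, let $\A_{\le\lambda}$ consist of the elements in which all occurring dominant coweights are $\le\lambda$.
\begin{enumerate}
\item[(i)] If $\lambda$ is maximal among the dominant coweights occurring in an element of $\A$, then $f_\lambda\in P^{\fS_\lambda}\mathsf{e}_\lambda$.
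\item[(ii)] Every member of $P^{\fS_\lambda}\mathsf{e}_\lambda$ is the coefficient of $u^\lambda$ in some element of $\A_{\le\lambda}$.
\end{enumerate}
The same holds, with all parameters zero, for the commutative ring $\bar\A$.
\end{theorem}

The theorem is stated over $\BC$ in the references.
Its proof applies over $\BZ$, because the strata of the space of triples are iterated affine bundles over partial flag varieties of $G$, whose equivariant cohomology rings are the rings $P^{\fS_\lambda}$.

By definition, $\MC=\Spec\bar\A$.
Summing the coordinates of $\lambda$ in each color gives a $\BZ^{Q_0}$-grading on $\A$, which defines the action of $T$.
Summing all the coordinates gives the grading used in \eqref{eq:B}.

For $k,l\in\BN$, let $\A_{[-k,l]}$ consist of the elements involving only coweights with all coordinates in $[-k,l]$.
By Theorem \ref{th:BFN}, it is a free left $\Lambda$-module of finite rank, and it specializes to the corresponding submodule of $\bar\A$.
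In particular, we have $\Lambda$-bimodules
\[
\E:=\A_{[0,1]}=\bigoplus_{0\le d\le v}\E_d,\qquad
\F:=\A_{[-1,0]}=\bigoplus_{0\le d\le v}\F_d,
\]
where $\E_d$ and $\F_d$ consist of the \emph{minuscule monopole operators}
\begin{equation}\label{eq:mono}
\sum_{\dim S=d}f_S\,\mathsf{e}_{1_S}u^{1_S}\quad\text{and}\quad
\sum_{\dim S=d}f_S\,\mathsf{e}_{-1_S}u^{-1_S},
\end{equation}
respectively.
Here $1_S$ is the indicator function of $S\subset\Omega$, and $S\mapsto f_S\in P$ is any $\fS$-equivariant map.
Note that $\E_0=\F_0=\Lambda$.

Put $\chi_{ij}=\delta_{ij}-\#\{i\to j\}$. For disjoint colored sets of variables, write
\[
\zeta(S,S')=\prod_{a\in S,\,b\in S'}(x_b-x_a)^{\chi_{i(a)i(b)}},\qquad
x_S^w=\prod_{a\in S}x_a^{w_{i(a)}}.
\]
Up to signs depending only on $\dim S$, the terms $\mathsf{e}_{1_S}u^{1_S}$ and $\mathsf{e}_{-1_S}u^{-1_S}$ specialize to
\begin{equation}\label{eq:EF}
E_S=\frac{u^{1_S}}{\zeta(S,S^c)},\qquad
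F_S=\frac{x_S^w\,u^{-1_S}}{\zeta(S^c,S)},\qquad\text{where }S^c=\Omega\setminus S.
\end{equation}

We now introduce the vertex algebra.
Let $L$ be the lattice with basis $\alpha_i$ $(i\in Q_0)$ and $\alpha_\infty$.
Define a bilinear form $\chi$ by
\[
\chi(\alpha_i,\alpha_j)=\chi_{ij},\quad \chi(\alpha_\infty,\alpha_i)=-w_i,\quad
\chi(\alpha_i,\alpha_\infty)=0,\quad \chi(\alpha_\infty,\alpha_\infty)=1.
\]
Its symmetrization $\chi(\alpha,\alpha')+\chi(\alpha',\alpha)$ makes $L$ an even lattice.
Let $V_L$ be the associated vertex algebra over $\BQ$, with cocycle $(-1)^\chi$ (see \cite{B,FLM}).
Its construction does not require the form to be definite or nondegenerate.
As in \cite{DG,MZ}, we write
\[
E^-(-\alpha,x)=\exp\Big(\sum_{m\ge1}\frac{\alpha(-m)}{m}x^m\Big)=\sum_{m\ge0}s_{\alpha,m}x^m.
\]
The monomials in the $s_{\alpha,m}$, applied to the vectors $\iota(e_\gamma)$, span the integral form $V_{L,\BZ}$.

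Regard $\BN^{Q_0}$ as a subset of $L$. For a colored set $S$ with $\dim S=d$, set
\[
\sigma(S)=\prod_{a\in S}E^-(-\alpha_{i(a)},x_a)\,\iota(e_d),\qquad
\sigma'(S)=\prod_{a\in S}E^-(-\alpha_{i(a)},x_a)\,\iota(e_{d+\alpha_\infty}).
\]
Let $U_d,U'_d\subset V_{L,\BZ}$ be the $\BZ$-spans of their coefficients, graded by $\deg s_{\alpha,m}=m$.
Let $\Lambda_d$ be the ring of integer polynomials in $d_i$ variables of each color $i$ that are symmetric in each color. Thus $\Lambda_v=\bar\Lambda$.
The coefficients in $\sigma(S)$ of distinct monomial symmetric polynomials are distinct monomials in the algebraically independent elements $s_{\alpha_i,m}$, $m\ge1$.
Hence $U_d$ and $U'_d$ are graded duals of $\Lambda_d$ under the pairings
\begin{equation}\label{eq:pair}
\langle g,\sigma(S)\rangle=\langle g,\sigma'(S)\rangle=g(x_S).
\end{equation}
Let $S+z$ be obtained from $S$ by replacing each $x_a$ by $x_a+z$.
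The formula for normally ordered products of vertex operators (see \cite[Chapter 8]{FLM}) gives
\begin{equation}\label{eq:Y}
Y(\sigma(S),z)\sigma'(S')=
\frac{\zeta(S+z,S')\,\zeta(S',S+z)}{x^w_{S+z}}\;\sigma'\big((S+z)\sqcup S'\big),
\end{equation}
expanded at $z=\infty$.
The same formula without the denominator holds with $\sigma$ in place of $\sigma'$.
So $\bigoplus_dU_d$ is a vertex algebra over $\BZ$, and $\bigoplus_dU'_d$ is a module over it.
Let $U$ and $U'$ be their quotients by the summands with $d\not\le v$, and let $U_+=\bigoplus_{0\ne d\le v}U_d$.
Every sufficiently long product of modes of elements of $U_+$ vanishes on $U$ and $U'$.
Therefore all exponentials and logarithms below are finite sums.

\section{The algebra $B(\A)$ and the Kirwan map}\label{sec:3}

In this section, we show that the relations among the operators \eqref{eq:mono} are quadratic.
We then deduce that the Kirwan map factors through $B(\A)$.

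\subsection{A presentation of $B(\A)$}

For $k,l\in\BN$ with $k+l\ge2$, let
\[
X_{l,k}=\E^{\otimes l}\otimes\F^{\otimes k},
\]
with tensor products over $\Lambda$.
For each pair of adjacent factors, take the kernel of their multiplication map to $\A$ and tensor it with the remaining factors.
Let $R_{l,k}\subset X_{l,k}$ be the sum of the images of these modules.

\begin{proposition}\label{prop:quad}
Multiplication induces an isomorphism $X_{l,k}/R_{l,k}\cong\A_{[-k,l]}$.
\end{proposition}

\begin{proof}
We first prove the analogous statement for $\bar\A$, writing $X$ and $R$ for the corresponding modules.
Let $n=k+l$.
For $0\le m\le v$, let $\omega_m$ be the dominant coweight of the form $1_S$ with $\dim S=m$.
For a sequence $\mathbf m=(m_1,\ldots,m_n)$ of such vectors, put
\[
X(\mathbf m)=\bar\E_{m_1}\otimes\cdots\otimes\bar\E_{m_l}\otimes\bar\F_{v-m_{l+1}}\otimes\cdots\otimes\bar\F_{v-m_n}.
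\]
The dominant coweight of the $j$th factor is $\lambda^j=\omega_{m_j}$ for $j\le l$, and $\lambda^j=\omega_{m_j}-\omega_v$ for $j>l$.
Call $\lambda=\sum_j\lambda^j$ the \emph{weight} of $\mathbf m$.
Multiplication sends $X(\mathbf m)$ into $\bar\A_{\le\lambda}$.
The coefficient of $u^\lambda$ in a product is the product of the coefficients of the $u^{\lambda^j}$.

Call $\mathbf m$ \emph{sorted} if $m_1\le\cdots\le m_n$.
Each dominant $\lambda\in[-k,l]^\Omega$ is the weight of exactly one sorted sequence, namely $m_j=\dim\{a\mid\lambda_a\ge l+1-j\}$.
For this sequence and any $a,b\in\Omega$, the numbers $\lambda^j_a-\lambda^j_b$ $(1\le j\le n)$ are all nonnegative or all nonpositive.
The same is true of the numbers $\lambda^j_a$.
Hence \eqref{eq:e} gives $\prod_j\bar{\mathsf e}_{\lambda^j}=\bar{\mathsf e}_\lambda$.
So the coefficient of $u^\lambda$, divided by $\bar{\mathsf e}_\lambda$, is the multiplication map
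\begin{equation}\label{eq:lead}
X(\mathbf m)\cong\bar P^{\fS_{\lambda^1}}\otimes_{\bar\Lambda}\cdots\otimes_{\bar\Lambda}\bar P^{\fS_{\lambda^n}}\longrightarrow\bar P^{\fS_\lambda}.
\end{equation}
The spectrum of the source parametrizes, for each color, a monic polynomial and $n$ monic divisors of it of prescribed degrees.
The spectrum of the target is the closed subscheme on which each divisor divides the next.
Thus \eqref{eq:lead} is surjective, and its kernel is generated by the kernels for adjacent pairs of factors.
By Theorem \ref{th:BFN} and induction on $\lambda$,
\begin{equation}\label{eq:span}
\bar\A_{\le\lambda}\text{ is the sum of the images of the sorted summands of weight }\le\lambda.
\end{equation}
This proves surjectivity.

Now let $\mathbf m$ have weight $\lambda$, and work modulo $R$ and the summands of smaller weight.
Apply \eqref{eq:span}, in the case of two factors, at positions $j$ and $j+1$.
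It moves any element of $X(\mathbf m)$ into the summand in which $m_j$ and $m_{j+1}$ are replaced by their coordinatewise minimum and maximum.
Finitely many such moves sort $\mathbf m$.
Suppose next that $\mathbf m$ is sorted.
If an element of two adjacent factors is killed by the two-factor map \eqref{eq:lead}, then its product involves only smaller coweights.
By \eqref{eq:span} again, it can be rewritten in summands of smaller weight.
So the whole kernel of \eqref{eq:lead} vanishes modulo $R$ and the summands of smaller weight.

Let $y\in X$ have product zero.
Refine dominance to a total order on the finitely many weights, and let $\lambda$ be the largest weight occurring in $y$.
We may assume that the part of $y$ of weight $\lambda$ lies in the sorted summand.
This part is killed by \eqref{eq:lead}, so it can be removed.
By induction, $y\in R$.

We return to $\A$.
All modules involved are finitely generated left $\Lambda$-modules, graded by the degree in the $x_a$ and the parameters.
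By the graded Nakayama lemma, $X_{l,k}\to\A_{[-k,l]}$ is surjective.
It splits because its target is free, so its kernel commutes with specialization.
Applying this with $k+l=2$ shows that, for all $k$ and $l$, the image of $R_{l,k}$ in $X$ is $R$.
Thus $X_{l,k}/R_{l,k}\to\A_{[-k,l]}$ is a split surjection that specializes to an isomorphism.
Its kernel is zero by Nakayama's lemma.
\end{proof}

Consider the ideal
\begin{equation}\label{eq:J}
J=\Lambda\cap\sum_{d\ne0}\E_d\F_d
\end{equation}
of $\Lambda$.

\begin{lemma}\label{lem:B}
The inclusion $\Lambda\subset\A_0$ induces an isomorphism $\Lambda/J\cong B(\A)$.
Moreover,
\[
\overline{B(\A)}=\bar\A\big/\big(\bar\E_d,\bar\F_d\mid d\ne0\big)=\BZ[\MC^T].
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:quad}, $\A$ is spanned by products of elements of the $\E_d$ followed by elements of the $\F_d$.
Such a product of degree zero lies either in $\Lambda$ or in some $\A_n\A_{-n}$ with $n>0$.
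So $\Lambda\to B(\A)$ is surjective, and it clearly kills $J$.
We also see that $\A_{-n}\subset\sum_{d\ne0}\A\F_d$ for $n>0$.

The projections $\E\to\E_0$ and $\F\to\F_0$ give a map $X_{l,k}\to\Lambda$.
The kernels for adjacent pairs are $\BZ^{Q_0}$-graded.
Those in $\E\otimes\E$ and $\F\otimes\F$ have no component of degree zero, and the one in $\E\otimes\F$ projects into $J$.
Hence $R_{l,k}$ is sent into $J$, and Proposition \ref{prop:quad} gives maps $\A_{[-k,l]}\to\Lambda/J$.
These are compatible as $k$ and $l$ grow, as one sees by inserting factors $1$.
The resulting map $\A\to\Lambda/J$ extends the quotient map on $\Lambda$ and kills $\A\F_d$ for $d\ne0$.
It therefore induces an inverse to $\Lambda/J\to B(\A)$.

In $\bar\A$, the ideal generated by the $\bar\E_d$ and $\bar\F_d$ with $d\ne0$ contains every element of nonzero $\BZ^{Q_0}$-degree, and its generators have nonzero $\BZ$-degree.
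This gives the last assertion.
\end{proof}

\subsection{A surjection onto equivariant cohomology}

The last step of the next proof uses the localized intersection pairing, as in \cite{HP}.

\begin{proposition}\label{prop:lower}
We have $\kappa(J)=0$. Hence $\kappa$ induces a surjection $B(\A)\to H^*_\BT(\fM)$.
\end{proposition}

\begin{proof}
Let $\emptyset\ne S\subset\Omega$ and $\lambda=1_S$. By \eqref{eq:e},
\begin{equation}\label{eq:const}
\mathsf e_\lambda u^\lambda\,\mathsf e_{-\lambda}u^{-\lambda}
=\pm\frac{n_S}{\prod_{\langle\beta,\lambda\rangle=-1}\beta(\beta-\hbar)},
\qquad
n_S=\prod_{\langle\xi,\lambda\rangle=-1}(\xi-\hbar)\prod_{\langle\xi,\lambda\rangle=1}(-\xi),
\end{equation}
with a sign depending only on $\dim S$.
The weights of $T^*N$ are the $\xi-\hbar$ and the $-\xi$.
So $n_S$ is the equivariant class of the linear subspace of $T^*N$ on which the coordinate subspace $\BC^S$ is a subrepresentation killed by the maps $V_i\to W_i$.

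Let $g\in J$.
Since $g$ equals its own coefficient of $u^0$, it is a sum over $S\ne\emptyset$ of the expressions \eqref{eq:const}, multiplied by polynomials depending equivariantly on $S$.
The class of $\fM$ in $\mathcal Y$ is the image of
\[
\varepsilon=\prod_{i(a)=i(b)}(x_a-x_b-\hbar)\in\Lambda,
\]
and $\varepsilon$ is divisible by the product of the factors $\beta-\hbar$ in \eqref{eq:const}.
Therefore
\begin{equation}\label{eq:push}
g\varepsilon=\sum_{d\ne0}\ \sum_{\dim S=d}\frac{f_S\,n_S}{\prod_{\langle\beta,1_S\rangle=-1}\beta}
\end{equation}
for an equivariant family $f_S\in P$.

Fix $d\ne0$.
Consider the pairs consisting of a point of $T^*N$ and a subrepresentation of dimension $d$ killed by the maps $V_i\to W_i$.
They form a vector bundle over $\prod_i\operatorname{Gr}(d_i,V_i)$, and this bundle maps properly to $T^*N$ with image in the unstable locus.
The family $f_S$ defines an equivariant class on the product of Grassmannians.
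By the localization formula, the inner sum in \eqref{eq:push} is the pushforward of this class from the bundle to $T^*N$.
Hence $g\varepsilon$ vanishes in $H^*_\BT(\mathcal Y)$.

Since $\BT$ contains a cocharacter acting by scalars on $T^*N$, the fixed loci $\mathcal Y^\BT$ and $\fM^\BT$ are projective.
So integrals over $\mathcal Y$ and $\fM$ are defined by localization, with values in $\operatorname{Frac}\Bbbk$.
For all $h\in\Lambda$,
\[
\int_\fM\kappa(g)\kappa(h)=\int_{\mathcal Y}g\varepsilon h=0.
\]
The pairing on the left is nondegenerate over $\operatorname{Frac}\Bbbk$, by Poincar\'e duality on $\fM^\BT$.
As $\kappa$ is surjective and $H^*_\BT(\fM)$ is free over $\Bbbk$, we get $\kappa(g)=0$.
\end{proof}

\section{Lattice vertex operators and the Hikita--Nakajima isomorphism}\label{sec:4}

In this section, we show that every element of $\ker\bar\kappa$ vanishes on $\MC^T$.
Together with Proposition \ref{prop:lower}, this will prove \eqref{eq:main}.

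For a commutative ring $R$, put
\[
\widehat U(R)=\bigoplus_{d\le v}\Hom_\BZ(\Lambda_d,R).
\]
This is the product of the homogeneous components of $U\otimes R$.
Hats have the same meaning for other graded spaces.
The values $\langle g,\phi\rangle$ are called the \emph{coordinates} of $\phi$.
For fixed $L$-degrees of $\phi$ and $\psi$, the operation $\phi_n\psi$ shifts the total degree by a constant.
The same holds for the other multilinear operations used below, coefficient by coefficient in $z$.
All of them therefore extend to the completions, and \emph{each coordinate of the result depends on only finitely many coordinates of the arguments}.
We use this repeatedly to reduce to finite sums.

\subsection{An integral formula for exponentials of currents}

Write $Y(\phi,z)=Y^+(\phi,z)+Y^-(\phi,z)$, where $Y^+$ contains the modes $\phi_n$ with $n<0$, and $Y^-$ contains those with $n\ge0$.
Recall that
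\begin{equation}\label{eq:normal}
Y(\psi_{-1}\phi,z)=Y^+(\psi,z)Y(\phi,z)+Y(\phi,z)Y^-(\psi,z).
\end{equation}
Binomials are expanded in nonnegative powers of their second variable.
For $\phi^1,\ldots,\phi^k\in U_+$, define
\begin{align}\label{eq:Theta}
\Theta_k(\phi^1,\ldots,\phi^k;z)
&=\Res_{z_1,\ldots,z_k}\frac{Y(\phi^1,z_1)\cdots Y(\phi^k,z_k)}{(z_1-z_2)\cdots(z_{k-1}-z_k)(z_k-z)}\nonumber\\
&=\sum_{j_1,\ldots,j_k\ge0}\phi^1_{-j_1-1}\,\phi^2_{j_1-j_2-1}\cdots\phi^k_{j_{k-1}-j_k-1}\,z^{j_k},
\end{align}
and put $\Theta_0=1$.
On a given vector of $U$ or $U'$, each coefficient of $z$ is a finite sum: the truncation property bounds $j_{k-1}$, then $j_{k-2}$, and so on.
Set
\[
M(\phi,z)=\sum_{k\ge0}(-1)^k\Theta_k(\phi,\ldots,\phi;z).
\]
This operator is defined over $\BZ$.

Let $R$ be a $\BQ$-algebra.
By induction on the $L$-degree, $c\mapsto\exp(c_{-1})\1$ is a bijection from $\widehat U_+(R)$ to $\1+\widehat U_+(R)$.
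We denote its inverse by $\Log$.
These are the exponential and logarithm of the pre-Lie product $\psi_{-1}\phi$, and \eqref{eq:insert} below is a form of the recursion for symmetric braces (cf.\ \cite{OG}).

\begin{lemma}\label{lem:exp}
Let $\phi\in\widehat U_+(R)$ and $c=\Log(\1+\phi)$. On $U$ and on $U'$, we have
\[
Y(\1+\phi,z)=\exp Y^+(c,z)\,\exp Y^-(c,z),\qquad M(\phi,z)=\exp\big(-Y^+(c,z)\big).
\]
In particular,
\begin{equation}\label{eq:factor}
M(\phi,z)\,Y(\1+\phi,z)=\exp Y^-(c,z).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $c\in U_+\otimes R$.
By \eqref{eq:normal} and induction,
\[
Y\big((c_{-1})^n\1,z\big)=\sum_{j}\binom nj Y^+(c,z)^jY^-(c,z)^{n-j},
\]
which gives the first formula.

For the second, we claim that
\begin{align}\label{eq:insert}
&\sum_{r=0}^k\Theta_{k+1}(\phi^1,\ldots,\phi^r,c,\phi^{r+1},\ldots,\phi^k;z)\nonumber\\
&\qquad=\sum_{r=1}^k\Theta_k(\phi^1,\ldots,c_{-1}\phi^r,\ldots,\phi^k;z)+\Theta_k(\phi^1,\ldots,\phi^k;z)\,Y^+(c,z).
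\end{align}
Put $z_{k+1}=z$, and let $y$ be the variable attached to $c$. For $r\ge1$,
\[
\frac1{(z_r-y)(y-z_{r+1})}=\frac1{z_r-z_{r+1}}\Big(\frac1{z_r-y}+\frac1{y-z_{r+1}}\Big).
\]
Taking $\Res_y$, we see that the $r$th term on the left of \eqref{eq:insert} is obtained from \eqref{eq:Theta} by inserting $Y^-(c,z_r)+Y^+(c,z_{r+1})$ just after $Y(\phi^r,z_r)$.
The term with $r=0$ is obtained by inserting $Y^+(c,z_1)$ at the front.
Summing over $r$ and using \eqref{eq:normal} proves the claim.

Now let $\phi(t)=\exp(tc_{-1})\1-\1$, so that $\phi'(t)=c+c_{-1}\phi(t)$.
By \eqref{eq:insert},
\[
\frac{d}{dt}M(\phi(t),z)=-M(\phi(t),z)\,Y^+(c,z).
\]
Since $M(0,z)=1$, the second formula follows on setting $t=1$.
\end{proof}

\subsection{The action on the homology of quiver varieties}

For $d\le v$, let $\cI_d$ be the kernel of the Kirwan map $\Lambda_d\to H^*(\fM(d))$.
Let $\cH_d\subset U'_d\otimes\BQ$ be its annihilator, and put $\cH=\bigoplus_d\cH_d$.
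Thus $\cH_d$ is the rational homology of $\fM(d)$.
Since $\fM(0)$ is a point, $\iota(e_{\alpha_\infty})\in\cH$.

The next proof uses Nakajima's Hecke correspondences \cite{N1,N2}.
The denominators $z_r-z_{r+1}$ arise as they do in Negu\c t's work on flags of sheaves \cite{Ne}.

\begin{lemma}\label{lem:Hecke}
For $i\in Q_0$, $k\ge1$ and $n\ge0$, the subspace $\cH$ is stable under
\begin{equation}\label{eq:chain}
\Res_{z_1,\ldots,z_k}\frac{z_k^n\,Y(\iota(e_{\alpha_i}),z_1)\cdots Y(\iota(e_{\alpha_i}),z_k)}{(z_1-z_2)\cdots(z_{k-1}-z_k)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $h$ run over the arrows of the doubled quiver that start at $i$, and let $t(h)$ be the target of $h$.
Let $x$ denote the variables of $\Lambda_d$, and give $z_1,\ldots,z_k$ the color $i$.
Let $A_j^{(r)}$ be the monic polynomial whose roots are the variables of color $j$ among $x,z_{r+1},\ldots,z_k$.
By \eqref{eq:pair} and \eqref{eq:Y}, the transpose of \eqref{eq:chain} sends $g\in\Lambda_{d+k\alpha_i}$ to
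\begin{equation}\label{eq:transpose}
\pm\Res_{z_k}\cdots\Res_{z_1}\ z_k^n\,g(x,z_1,\ldots,z_k)
\prod_{r=1}^k\frac{A^{(r)}_i(z_r)^2}{z_r^{w_i}\prod_hA^{(r)}_{t(h)}(z_r)}\ \prod_{r=1}^{k-1}\frac1{z_r-z_{r+1}},
\end{equation}
expanded at infinity first in $z_1$, then in $z_2$, and so on.
We must show that this lies in $\cI_d$ when $g\in\cI_{d+k\alpha_i}$.

We construct spaces $Z_{k+1}=\fM(d),Z_k,\ldots,Z_1$, each carrying a family of stable representations with zero moment map.
Suppose that $Z_{r+1}$ and its family $\V$ are given.
By stability, the maps leaving the vertex $i$ embed $\V_i$ as a subbundle of $W_i\oplus\bigoplus_h\V_{t(h)}$.
Let $\mathcal C$ be the quotient, let $p:\mathbb P(\mathcal C)\to Z_{r+1}$ be its bundle of lines, and let $\ell$ be the tautological line bundle.
Define $\V'_i$ to be the preimage of $\ell$, and put $\V'_j=\V_j$ for $j\ne i$.
The projections of $\V'_i$ to $W_i$ and to the $\V_{t(h)}$ extend the maps leaving $i$.
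Together with the other maps of $\V$, they make $\V'$ a family of framed representations containing $\V$.
All its maps into the vertex $i$ have image in $\V_i$.

The family $\V'$ is stable.
Indeed, a subrepresentation killed by the maps to $W$ meets $\V$ trivially, so it is concentrated at $i$ and is killed by all maps leaving $i$.
These maps are jointly injective on $\V'_i$.

The moment map of $\V'$ vanishes on $\V$, so it defines a morphism $\ell\to\mathcal B$.
Here we take $\mathcal B=\V_i$ if $r=k$.
If $r<k$, we take $\mathcal B$ to be the corank-one subbundle of $\V_i$ coming from $Z_{r+2}$.
This is possible because each term of the moment map is a map from $\V'_i$ to $\V$ or $W_i$, followed by a map of the family $\V$ into the vertex $i$.
Let $Z_r\subset\mathbb P(\mathcal C)$ be the zero locus of $\ell\to\mathcal B$, with the family $\V'$.

Identify $z_r$ with $c_1(\ell)$.
Up to sign, the Euler class $\varepsilon_r$ of $\ell^{-1}\otimes\mathcal B$ is $A^{(r)}_i(z_r)$ if $r=k$, and $A^{(r)}_i(z_r)/(z_r-z_{r+1})$ if $r<k$.
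For a polynomial $f$ over $H^*(Z_{r+1})$, the projective bundle formula gives
\[
p_*f(z_r)=\pm\Res_{z_r}\frac{f(z_r)\,A^{(r)}_i(z_r)}{z_r^{w_i}\prod_hA^{(r)}_{t(h)}(z_r)}.
\]
If $f$ restricts to zero on $Z_r$, then $f\varepsilon_r=0$ on $\mathbb P(\mathcal C)$, and so $p_*(f\varepsilon_r)=0$ on $Z_{r+1}$.

The family on $Z_1$ defines a map to $\fM(d+k\alpha_i)$, so $z_k^ng$ vanishes on $Z_1$.
Applying the last observation for $r=1,\ldots,k$ shows that \eqref{eq:transpose} vanishes on $\fM(d)$.
\end{proof}

Set
\[
C=\{c\in U_+\otimes\BQ\mid c_n\cH\subset\cH\text{ for all }n\ge0\}.
\]
Like $\cH$, this space is homogeneous for both gradings.
Let $\mathcal D$ be the translation operator.
The identities
\[
(\mathcal Dc)_n=-nc_{n-1},\qquad (c_mc')_n=\sum_{j=0}^m(-1)^j\binom mj[c_{m-j},c'_{n+j}]\quad(m\ge0)
\]
show that $C$ is closed under $\mathcal D$ and under the products $c_mc'$ with $m\ge0$.
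For a $\BQ$-algebra $R$, put
\[
\cZ(R)=\{\nu\in\1+\widehat U_+(R)\mid\Log\nu\in\widehat C(R)\}.
\]
This set is defined by polynomial equations over $\BQ$ that do not depend on $R$, each involving finitely many coordinates.

\begin{lemma}\label{lem:one}
For $i\in Q_0$ and $t\in R$, we have $\Log(\1+t\,\iota(e_{\alpha_i}))\in C\otimes R$.
\end{lemma}

\begin{proof}
We may take $R=\BQ[t]$.
Let $\phi=t\,\iota(e_{\alpha_i})$ and $c=\Log(\1+\phi)\in U_+\otimes R$.
Write $\Theta_k$ for $\Theta_k(\phi,\ldots,\phi;z)$.
The product $\Theta_{k-1}Y(\phi,z)$ is given by the sum \eqref{eq:Theta} with $j_k$ running over all of $\BZ$.
So $\Theta_{k-1}Y(\phi,z)-\Theta_k$ is the part with $j_k<0$, and its coefficient of $z^{-n-1}$ is $t^k$ times \eqref{eq:chain}.
By \eqref{eq:factor},
\[
\exp Y^-(c,z)=1+\sum_{k\ge1}(-1)^{k-1}\big(\Theta_{k-1}Y(\phi,z)-\Theta_k\big).
\]
The coefficients of this series preserve $\cH$ by Lemma \ref{lem:Hecke}.
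So do those of its logarithm $Y^-(c,z)$.
\end{proof}

If there is no loop at $i$, the logarithm in Lemma \ref{lem:one} is just $t\,\iota(e_{\alpha_i})$.
This is the relation $\iota(e_{\alpha_i})_{-1}\iota(e_{\alpha_i})=0$ used in \cite{MZ}.

For a colored set $S$, put $\zeta(S)=\prod_{a\in S}\zeta(S\setminus\{a\},\{a\})$.

\begin{lemma}\label{lem:soliton}
Let $K$ be a field of characteristic zero. Let $t_a,x_a\in K$ for $a\in\Omega$, with the $x_a$ distinct. Then
\begin{equation}\label{eq:nu}
\nu=\sum_{S\subset\Omega}\Big(\prod_{a\in S}t_a\Big)\zeta(S)\,\sigma(S)
\end{equation}
lies in $\cZ(K)$.
\end{lemma}

\begin{proof}
Let $\fL^+$ and $\fL^-$ be the spans of the operators $c_n$ on $U\otimes\BQ$ with $c\in C$, for $n<0$ and $n\ge0$ respectively.
By the commutator formula and the closure properties of $C$, these spaces and their sum $\fL$ are nilpotent Lie algebras graded by $L$.
Moreover, $\fL^+=\{c_{-1}\mid c\in C\}$ and $\fL^-\1=0$.
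Induction on the $L$-degree gives
\[
\exp(\fL\otimes R)=\exp(\fL^+\otimes R)\,\exp(\fL^-\otimes R)
\]
for every $\BQ$-algebra $R$.
Hence the set $\{\exp(c_{-1})\1\mid c\in C\otimes R\}$ is stable under $\exp(\fL\otimes R)$.
Since each equation of $\cZ$ involves finitely many coordinates, $\cZ(R)$ is stable under this group as well.

Let $c\in C\otimes K$, and let $z$ be an indeterminate.
Applying the last statement to the rings $K[z^{-1}]/(z^{-m})$, we see that $\exp Y^-(c,z)$ maps $\cZ(K)$ into $\cZ(K[[z^{-1}]])$.
The operator $\exp Y^+(c,z)$ preserves $\cZ(K((z^{-1})))$, because only finitely many of the modes in $Y^+(c,z)$ affect a given coordinate.
By Lemmas \ref{lem:exp} and \ref{lem:one}, we conclude that
\begin{equation}\label{eq:step}
\big(1+tY(\iota(e_{\alpha_i}),z)\big)\,\cZ(K)\subset\cZ\big(K((z^{-1}))\big)\quad\text{for }t\in K.
\end{equation}

It suffices to prove the lemma when the $x_a$ and $t_a$ are algebraically independent.
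For $\Omega'\subset\Omega$, let $\nu_{\Omega'}$ be the part of \eqref{eq:nu} with $S\subset\Omega'$.
Then $\nu_\emptyset=\1$.
For $a\notin\Omega'$, the formula \eqref{eq:Y} for $\sigma$ shows that the expansion of $\nu_{\Omega'\cup\{a\}}$ at $x_a=\infty$ is
\[
\big(1+t_aY(\iota(e_{\alpha_{i(a)}}),x_a)\big)\,\nu_{\Omega'}.
\]
The lemma follows from \eqref{eq:step} by induction on $|\Omega'|$.
\end{proof}

\subsection{The isomorphism}

We now choose the $t_a$ so that the coordinates of $\nu$ are monopole operators.

\begin{proposition}\label{prop:upper}
Every $g\in\cI_v$ lies in the ideal $\sum_{d\ne0}\bar\E_d\,\bar\A$ of $\bar\A$.
\end{proposition}

\begin{proof}
Let $K$ be the field of rational functions over $\BQ$ in the $x_a$ and the $u^\lambda$. It contains $\bar\A$.
In Lemma \ref{lem:soliton}, take $t_a=F_{\{a\}}$.
Since
\[
\prod_{a\in S}\zeta(\Omega\setminus\{a\},\{a\})=\zeta(S^c,S)\,\zeta(S),
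\]
formula \eqref{eq:EF} gives
\[
\nu=\sum_{S\subset\Omega}F_S\,\sigma(S).
\]
By \eqref{eq:pair}, the coordinate of $\nu$ at $f\in\Lambda_d$ is $\sum_{\dim S=d}f(x_S)F_S\in\bar\F_d$.
Thus $\nu=\1+\phi$ with $\phi\in\widehat U_+(\bar\A)$.

By Lemma \ref{lem:soliton}, $c=\Log\nu$ lies in $\widehat C(K)$.
So all coefficients of $\exp Y^-(c,z)\,\iota(e_{\alpha_\infty})$ lie in $\widehat\cH(K)$, and are annihilated by $g$.
By \eqref{eq:factor},
\begin{equation}\label{eq:zero}
\big\langle g,\,M(\phi,z)\,Y(\nu,z)\,\iota(e_{\alpha_\infty})\big\rangle=0.
\end{equation}
The operator $M(\phi,z)$ is defined over $\BZ$ and involves only nonnegative powers of $z$.
For reasons of degree, there are therefore polynomials $g_d(z)\in\Lambda_d\otimes\bar\A[z]$ such that
\[
\langle g,M(\phi,z)\psi\rangle=\langle g_d(z),\psi\rangle\quad\text{for all }\psi\in U'_d.
\]
Since $M(\phi,z)-1$ raises the $L$-degree, $g_v(z)=g$.
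By \eqref{eq:Y}, equation \eqref{eq:zero} reads
\[
\sum_{S\subset\Omega}\frac{F_S}{x^w_{S+z}}\;g_{\dim S}(z)(x_{S+z})=0.
\]
This is an identity between expansions at infinity of rational functions of $z$.
Hence it holds in $K(z)$, and we may set $z=0$.
By \eqref{eq:EF}, we have $u^{1_\Omega}F_S/x^w_S=E_{S^c}$.
Multiplying by $u^{1_\Omega}$, we obtain
\begin{equation}\label{eq:relation}
g+\sum_{d\le v,\ d\ne v}\ \sum_{\dim S=d}E_{S^c}\;g_d(0)(x_S)=0.
\end{equation}
As $g_d(0)\in\Lambda_d\otimes\bar\A$, the inner sum lies in $\bar\E_{v-d}\,\bar\A$.
\end{proof}

For example, let $Q$ have one vertex and no arrows, and let $v=1$.
Then $\fM=T^*\mathbb P^{w-1}$, and for $g=x^w$ the relation \eqref{eq:relation} is the defining equation $x^w-E_\Omega F_\Omega=0$ of $\MC$.

We can now prove the main theorem.

\begin{theorem}\label{th:main}
Let $Q$ be any finite quiver, and let $v,w\in\BN^{Q_0}$.
Then the Kirwan map induces isomorphisms of graded rings
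\[
B(\A)\cong H^*_\BT(\fM,\BZ)\quad\text{and}\quad\BZ[\MC^T]\cong H^*(\fM,\BZ).
\]
In particular, $\MC^T$ is finite and flat over $\BZ$, and $\BF[\MC^T]\cong H^*(\fM,\BF)$ for every field $\BF$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:lower}, $\kappa$ induces a surjection $B(\A)\to H^*_\BT(\fM)$.
By Lemma \ref{lem:B} and Theorem \ref{th:Kirwan}, specialization gives surjections
\[
\Lambda_v\longrightarrow\BZ[\MC^T]\longrightarrow H^*(\fM),
\]
whose composite has kernel $\cI_v$.
By Proposition \ref{prop:upper} and Lemma \ref{lem:B}, the first map kills $\cI_v$.
So the second map is an isomorphism.

Since $H^*_\BT(\fM)$ is free over $\Bbbk$, the kernel of $B(\A)\to H^*_\BT(\fM)$ is a direct summand of $B(\A)=\Lambda/J$.
It is nonnegatively graded and has zero specialization, so it vanishes.
The last assertions follow because $H^*(\fM)$ is free of finite rank.
\end{proof}

The corresponding statement for a subtorus of $\BT$ follows by specializing the parameters.
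We finish with the isomorphism conjectured in \cite{Z}.
The proof reverses the deduction made in \cite{K1}.

\begin{corollary}\label{cor:Zhu}
Let $\overline{\mathrm{Gr}}{}^\lambda$ be a spherical Schubert variety in the affine Grassmannian of a complex adjoint group of type ADE, with maximal torus $T$.
Let $\mathcal L$ be the line bundle of level one.
Then the restriction map
\[
H^0\big(\overline{\mathrm{Gr}}{}^\lambda,\mathcal L\big)\longrightarrow H^0\big((\overline{\mathrm{Gr}}{}^\lambda)^T,\mathcal L\big)
\]
is an isomorphism.
\end{corollary}

\begin{proof}
The map is surjective by \cite{Z}, so it suffices to compare dimensions.
Let $Q$ be the Dynkin quiver, and let the $w_i$ be the coefficients of $\lambda$ in the basis of fundamental coweights.
For $\mu\le\lambda$, let the $v_i$ be the coefficients of $\lambda-\mu$ in the basis of simple coroots.
The source is dual to a level-one Demazure module, which is the local Weyl module of highest weight $\lambda$ by \cite{FL}.
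The weight space of this module at $\mu$ has dimension $\dim H^*(\fM(v),\BC)$ (see \cite{N2,KN}).

Suppose that $\mu$ is dominant.
A $T$-stable neighborhood of the point $t^\mu$ in $\overline{\mathrm{Gr}}{}^\lambda$ is the product of the transversal slice and a representation of $T$ without zero weights.
By \cite{BFN2}, the slice is the Coulomb branch for $(Q,v,w)$, compatibly with the torus actions.
So by Theorem \ref{th:main}, the fixed subscheme has length $\dim H^*(\fM(v),\BC)$ at $t^\mu$.
Both the lengths and the weight multiplicities are invariant under the Weyl group.
Summing over all $\mu$ gives the result.
\end{proof}

\end{document}
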